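# Continuous inextendibility of stable big bangs, generic Gowdy spacetimes and the Mixmaster universe

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two obstructions to extending a globally hyperbolic spacetime with a continuous Lorentzian metric. Neither assumes symmetry. We deduce the $C^0$ form of strong cosmic censorship for open sets of Einstein–scalar field data without symmetry, for $T^3$-Gowdy vacuum spacetimes, and for vacuum Bianchi VIII and IX spacetimes. We also show that the radiation and dust FLRW big bangs admit no continuous extension.

## 1. Introduction

Throughout, $(M,g)$ is a smooth, connected, time-oriented, globally hyperbolic spacetime of dimension $n+1$. A *$C^0$-extension* realizes $M$ as a proper open subset of a connected smooth manifold to which $g$ extends as a continuous Lorentzian metric. No field equation, symmetry or causality condition is imposed on the extension.

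The past boundary $\partial^-M$ consists of the points of $\partial M$ from which a smooth timelike curve starts and then lies in $M$, where it is future-directed. The future boundary $\partial^+M$ is defined dually. We call $M$ *past $C^0$-inextendible* if $\partial^-M=\emptyset$ in every $C^0$-extension. We use two known facts.

* **(F1)** In every $C^0$-extension, $\partial^+M\cup\partial^-M\ne\emptyset$ [S1].
* **(F2)** If $M$ is future timelike geodesically complete, then $\partial^+M=\emptyset$ [GLS].

The $C^0$ form of strong cosmic censorship asserts that generic maximal developments have no $C^0$-extension. It fails at the Cauchy horizons of rotating black holes [DL], but is expected to hold at spacelike singularities. Curvature blow-up alone does not imply it.

### Previous results

Sbierski proved that the Schwarzschild spacetime is $C^0$-inextendible [S1, S2]. His method has been extended to Kasner spacetimes [Mi], warped-product black holes [Mo, G1] and Vaidya spacetimes [MSS]. Gunara [G2] treated two-step nilpotent cosmologies and classified the extendible vacuum Bianchi II solutions. That paper expressly leaves out inhomogeneous genericity and stable big bangs with positive exponents. For "expanding singularities" without symmetry, Chruściel and Klinger [CK] restricted the boundary of an extension, but did not exclude noncompact null boundaries.

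For the classes considered here, the best results known to me are these.

* **Stable big bangs.** $C^2$-inextendibility follows from curvature blow-up [Sp, FRS, FU, OPR, FGR].
* **Generic $T^3$-Gowdy, and Bianchi VIII and IX other than Taub–NUT.** Ringström proved $C^2$-inextendibility [R5, R1].
* **FLRW with particle horizons.** Locally Lipschitz extensions are excluded [S3], as are continuous extensions with certain symmetries [GL, GB]. The unrestricted $C^0$ results [S4, Li] require the absence of particle horizons.

### New results

**Theorem 1 (no symmetry).** Suppose that the past of a Cauchy hypersurface of $M$ is $(0,T]\times\Sigma$, with $\Sigma$ closed and $g=-N^2dt^2+\bar g_t$. Put $K=(2N)^{-1}\partial_t\bar g_t$. Assume that, as $t\to0$,
$$N\to1\ \text{in }C^1(\Sigma),\qquad t\operatorname{tr}K\to1\ \text{uniformly},\qquad \limsup_{t\to0}\,\max_\Sigma\lambda_{\max}(tK)<1. \tag{1}$$
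Then $M$ is past $C^0$-inextendible. In particular, for smooth initial data:

1. The maximal developments of all Einstein–scalar field data in Speck's open neighbourhood of the FLRW data on $S^3$ [Sp] are $C^0$-inextendible.
2. So are the future complete developments of Fajman and Urban [FU] near hyperbolic FLRW data.
3. The big bang solutions of [FRS] and [OPR] are past $C^0$-inextendible. These include open sets of vacuum solutions for $n\ge10$.

To my knowledge, these are the first open sets of data without symmetry whose developments are proved to be both singular and $C^0$-inextendible.

**Theorem 2 (Gowdy).** The maximal developments of Ringström's open and dense set of smooth $T^3$-Gowdy vacuum data are $C^0$-inextendible.

**Theorem 3 (Mixmaster).** A maximal vacuum development of Bianchi type VIII or IX has a $C^0$-extension if and only if it is locally rotationally symmetric, that is, of NUT or Taub–NUT type.

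**Theorem 4 (FLRW).** Let $g=-dt^2+a(t)^2\bar g$ on $(0,T)\times\Sigma$, with $(\Sigma,\bar g)$ complete and $n\ge2$. Suppose that $C^{-1}t^p\le a(t)\le Ct^p$ near $t=0$, where $p>0$. If $p<1$, or if $\Sigma$ is compact, then $M$ is past $C^0$-inextendible.

For $n=3$ this covers radiation ($p=1/2$) and dust ($p=2/3$), with any spatial curvature and any cosmological constant.

### Method

Flores, Herrera and Sánchez [FHS] study the ideal boundary of a metric without symmetry by trapping its cones between those of two conformally equivalent models, $g_{cl}\prec g\prec g_{op}$. If the gap between the cones is integrable, the boundary of $g$ is at least as large as that of the model.

We use a similar comparison in a hypothetical extension, where the two models are flat. The gap now tends to zero but need not be integrable. We show that the error accumulated over all scales costs only an arbitrarily small power. The boundary must therefore be almost as large, in volume, as a hypersurface (Theorem A). Used at a single scale, the same comparison forces a tidal curvature to vanish (Theorem B).

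Cone comparison for continuous metrics also goes back to [CG, S1], and Lemma 1 is a version of the boundary charts of [GL, S2]. Volume collapse as a measure of the strength of a singularity is due to Tipler [T]; see Le [Le] for volume–distance criteria. The scaling in Theorem B is that of the Penrose limit [P].

## 2. Comparison at a boundary point

Suppose that $o\in\partial^-M$ in some extension. Choose coordinates $x=(x^0,\bar x)$ on a ball $\mathcal B$ centred at $o$, such that $g(o)$ is the Minkowski metric $\eta$ and the positive $x^0$-axis is a future-directed curve in $M$. Write $e_0=\partial/\partial x^0$, and let $e$ be the Euclidean metric, with norm $|\cdot|$.

After shrinking $\mathcal B$, all causal vectors satisfy $|\bar v|\le2|v^0|$, and all vectors in the cone $\mathcal C=\{|\bar v|<v^0/2\}$ are timelike. Fix any point $q$ on the positive axis. The symbols $I^\pm$ and $J^\pm$ refer to $M$.

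**Lemma 1.** There are a coordinate cylinder $B$ about $o$ and a Lipschitz function $f$ with $f(0)=0$, such that $O=\{x\in B:x^0>f(\bar x)\}$ has the following properties.

1. $O\subset I^-(q)\subset M$, and the graph of $f$ is disjoint from $M$.
2. A causal curve in $B$ that starts in $O$ and has increasing $x^0$ stays in $O$.
3. If $a,b\in O$ are close to $o$, the future causal curves in $O$ from $a$ to $b$ lie in one compact subset of $O$. If there is such a curve, there is a longest one, and it is a geodesic of $M$.

*Proof.* Consider the open set
$$\Omega=\{x\in\mathcal B:\ q-x\in\mathcal C,\ [x,q]\subset M\}\subset I^-(q).$$
We claim that
$$x\in\Omega,\quad z\in\mathcal B,\quad z-x\in\mathcal C,\quad q-z\in\mathcal C\quad\Longrightarrow\quad z\in\Omega. \tag{2}$$
Move a point $z_\lambda$ linearly from the midpoint of $[x,q]$ to $z$. The broken paths $x\to z_\lambda\to q$ are timelike. The set of $\lambda$ for which the path lies in $M$ is nonempty and open. It is closed because all such paths lie in the compact set $J^+(x)\cap J^-(q)\subset M$. This proves (2).

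Take $B=\{|x^0|<r,\ |\bar x|<r/8\}$ with closure in $\mathcal B\cap(q-\mathcal C)$. The set $\Omega$ contains the positive axis in $B$ but not $o$. By (2), $O=\Omega\cap B$ is the strict epigraph of a $2$-Lipschitz function $f$ with $f(0)=0$. As $O$ is connected, $e_0$ is future-directed throughout $O$.

If $z$ lies on the graph, then (2), applied to points of $\Omega$ tending to $z$, gives $(z,q]\subset M$. Since $z\notin\Omega$, we have $z\notin M$. This proves part 1.

Suppose that a curve as in part 2 starts at $a$. Until it first meets the graph, it lies in the compact set $J^+(a)\cap J^-(q)\subset M$. Hence it never meets the graph.

The curves in part 3 lie in
$$J^+(a)\cap J^-(b)\cap\{|x-a|\le3|b-a|\}\cap\{x^0\ge f(\bar x)\},$$
which is a compact subset of $O$ by part 1. Parametrized by $x^0$, they are uniformly Lipschitz. The limit curve theorem and upper semicontinuity of length give a longest curve. It is a geodesic because $g$ is smooth on $O$. ∎

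Let $d$ be the time separation of the spacetime $O$. We call the longest curves in $O$ *maximizers* and parametrize them affinely on $[0,1]$. They need not maximize length in $M$.

**Lemma 2.** For each small $\varepsilon>0$, the following holds for all $a,b\in O$ sufficiently close to $o$. If $b$ lies in the causal future of $a$ within $O$, then
$$\big|d(a,b)^2+\eta(b-a,b-a)\big|\le\varepsilon|b-a|^2. \tag{3}$$
If $b=a+he_0$ with $h>0$, then every maximizer $\gamma$ from $a$ to $b$ satisfies
$$|\gamma(s)-a-she_0|\le C_0\sqrt\varepsilon\,h, \tag{4}$$
where $C_0$ is an absolute constant.

*Proof.* Consider the flat metrics $g_{cl}=\eta+\varepsilon e$ and $g_{op}=\eta-\varepsilon e$. Near $o$ we have $g_{op}\le g\le g_{cl}$ as quadratic forms, so the cones of $g$ lie between theirs.

A $g$-causal curve is $g_{op}$-causal and is at least as long for $g_{op}$. Hence $d(a,b)^2\le-g_{op}(b-a,b-a)$.

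If $b-a$ is $g_{cl}$-timelike, the straight segment lies in $O$ by Lemma 1, and so $d(a,b)^2\ge-g_{cl}(b-a,b-a)$. Otherwise this inequality is trivial. This proves (3).

For (4), shrink the neighbourhood so that (3) applies to points of $\gamma$. Put $\xi=(\gamma(s)-a)/h$, so that $|\xi|\le3$. We have $d(a,\gamma(s))=s\,d(a,b)$ and $d(\gamma(s),b)=(1-s)\,d(a,b)$. By (3),
$$(\xi^0)^2-|\bar\xi|^2=s^2+O(\varepsilon),\qquad (1-\xi^0)^2-|\bar\xi|^2=(1-s)^2+O(\varepsilon).$$
Subtracting gives $\xi^0=s+O(\varepsilon)$, and then $|\bar\xi|^2=O(\varepsilon)$. ∎

## 3. The volume obstruction

**Theorem A.** Suppose that every past-inextendible timelike curve in $M$ contains a point $q$ for which there are a smooth function $u:I^-(q)\to(0,\infty)$ and constants $\Lambda\ge1$, $\delta>0$ with the following properties.

* **(A1)** $u$ increases along future-directed timelike curves and tends to $0$ at the past end of past-inextendible ones.
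* **(A2)** Along every affinely parametrized future-directed timelike geodesic, $\dot u(s_1)\le\Lambda\,\dot u(s_2)$ for $s_1\le s_2$.
* **(A3)** $\operatorname{Vol}\{u<\rho\}=O(\rho^{1+\delta})$ as $\rho\to0$.

Then $M$ is past $C^0$-inextendible.

*Proof.* Suppose that $o\in\partial^-M$. The axis in Section 2 is past-inextendible in $M$, so we may arrange that $u$ is defined on $O$. Choose, in this order,
$$\alpha\in\Big(\frac1{1+\delta},1\Big),\qquad \mu\in(0,\tfrac14]\ \text{ with }\ 4\Lambda\mu\le\mu^\alpha,\qquad \varepsilon\ \text{ with }\ C_0\sqrt\varepsilon<\frac\mu4 .$$
Let $Z$ be the graph of $f$ over a small closed ball about $0$. Take $Z$ and $h_0>0$ so small that Lemma 2 applies to all points $z+he_0$ with $z\in Z$ and $0<h\le h_0$.

Fix such $z$ and $h$. For $0<h'<h$, let $\gamma$ be a maximizer from $a=z+h'e_0$ to $b=z+he_0$, and put $\varphi=u\circ\gamma$. By (A2) and the mean value theorem,
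$$\frac{\varphi(2\mu)-\varphi(0)}{2\mu}\le\Lambda\,\frac{\varphi(1)-\varphi(2\mu)}{1-2\mu}\le2\Lambda\,u(b).$$
By (4), the vector $\gamma(2\mu)-(z+\mu he_0)$ is within $\mu h/4$ of $\big(\mu h+(1-2\mu)h'\big)e_0$. It therefore belongs to $\mathcal C$. Lemma 1 and (A1) give
$$u(z+\mu he_0)\le\varphi(2\mu)\le u(a)+4\Lambda\mu\,u(b).$$
Since $z\notin M$, (A1) gives $u(a)\to0$ as $h'\to0$. Thus
$$u(z+\mu he_0)\le\mu^\alpha\,u(z+he_0).$$

The function $u$ is bounded on the compact set $Z+h_0e_0$. Iteration and monotonicity in $h$ now give $u(z+he_0)\le Ch^\alpha$, uniformly in $z\in Z$.

For small $\rho$, the set $\{u<\rho\}$ therefore contains the layer of height $(\rho/C)^{1/\alpha}$ above $Z$. The density $\sqrt{|\det g|}$ is bounded below near $o$, so $\operatorname{Vol}\{u<\rho\}\ge c\rho^{1/\alpha}$. Since $1/\alpha<1+\delta$, this contradicts (A3). ∎

The theorem fails for $\delta=0$, as the half-space $\{x^0>0\}$ of Minkowski space with $u=x^0$ shows.

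## 4. Proofs of Theorems 1 and 4

*Proof of Theorem 1.* By (1), after decreasing $T$ there are $0<p'<p<\beta<1$ with
$$NK\le\frac{p'}t\,\bar g_t,\qquad N\operatorname{tr}K\ge\frac\beta t .$$
Integrating $\partial_t\bar g_t=2NK$ gives
$$\bar g_t\ge(t/T)^{2p'}\bar g_T,\qquad d\mathrm{vol}_{\bar g_t}\le(t/T)^\beta\,d\mathrm{vol}_{\bar g_T}. \tag{5}$$
In particular $|\nabla N|_{\bar g_t}\le Ct^{-p'}$. So for small $t$ we have $|\nabla N|_{\bar g_t}\le(p-p')/t$ and $\frac12\le N\le2$. Every past-inextendible timelike curve has $t\to0$ and thus enters this region. Take $q$ there and put $u=t^{1+p}$. Then (A1) holds.

Let $\nu$ be the future unit normal of the slices. Write the tangent of a future timelike geodesic as $E\nu+w$ with $w\perp\nu$. Then $E=N\dot t$ and $|w|\le E$. Since $\nabla_\nu\nu$ is the spatial gradient of $\log N$,
$$\dot E=-K(w,w)-E\,w(\log N)\ge-\frac{pE^2}{Nt}=-\frac{pE\,\dot t}{t}.$$
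Hence $t^pE$ is nondecreasing. As $\dot u=(1+p)t^pE/N$, (A2) holds with $\Lambda=4$.

By (5), $\operatorname{Vol}\{u<\rho\}=O(\rho^{(1+\beta)/(1+p)})$. This is (A3), and Theorem A applies.

For the three consequences, we use the following conclusions of [Sp, FU, FRS, OPR]. Each singular end has a constant mean curvature foliation with zero shift. If $t$ is normalized so that the singularity is at $t=0$, then:

* $\|N-1\|_{C^1(\Sigma)}\to0$ and $t\operatorname{tr}K\to1$;
* the eigenvalues of $tK$ converge uniformly to continuous functions $p_i$ with $p_i+p_j-p_l<1$ whenever $i\ne j$. (In [Sp, FU] they are all close to $1/3$.)

Taking $l=j$ gives $p_i<1$, so (1) holds. This proves part 3. In [Sp] both ends are of this form, so (F1) gives part 1. Part 2 follows from (F1) and (F2). ∎

*Proof of Theorem 4.* Take $q$ with $t(q)$ small, and $u=t^{1+p}$. A unit-speed timelike geodesic satisfies $\dot t^2=1+J^2/a^2$ for a constant $J$. Hence $\dot u$ is comparable, uniformly in $J$, to the increasing function $(t^{2p}+J^2)^{1/2}$. This gives (A2).

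Under either hypothesis, $I^-(q)$ projects into a compact subset of $\Sigma$. For $p<1$ this holds because $\int_0 dt/a<\infty$. So $\operatorname{Vol}\{u<\rho\}=O(\rho^{(1+np)/(1+p)})$ in $I^-(q)$. The exponent exceeds $1$ since $n\ge2$, and Theorem A applies. ∎

## 5. The tidal obstruction

Near Gowdy spikes, and during Mixmaster oscillations, the largest Kasner exponent need not stay away from $1$. We therefore need a criterion that uses only a sequence of small regions.

Call a nonconstant causal geodesic segment $\gamma$ *tide-free* if $R(Y,\dot\gamma,\dot\gamma,Y)=0$ for every $Y\perp\dot\gamma$ at every point of $\gamma$.

Let $\hat M$ be the universal cover of $M$, and let $c$ be a past-inextendible timelike curve in $\hat M$. Let $g_\infty$ be a smooth Lorentzian metric on a ball $U\subset\mathbb R^{n+1}$ about $0$, with coordinates $y$ and with $dy^0$ timelike. We call $g_\infty$ a *blow-up along $c$* if there are embeddings $\Phi_k:U\to\hat M$, numbers $L_k>0$ and time functions $T_k$ on $\hat M$ such that:

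* the points $\Phi_k(0)$ lie on $c$ and run to its past end;
* $T_k\circ\Phi_k=y^0$;
* $g_k:=L_k^{-2}\Phi_k^*g\to g_\infty$ in $C^\infty_{loc}(U)$.

**Theorem B.** Suppose that every past-inextendible timelike curve in $\hat M$ has a blow-up containing no tide-free segment. Then $M$ is past $C^0$-inextendible.

*Proof.* Suppose that $o\in\partial^-M$. The set $O$ of Lemma 1 is contractible, so we may lift it and regard it as an open subset of $\hat M$. Its axis $c$ is past-inextendible. Given any blow-up along $c$, we construct a tide-free segment in it. We identify $U$ with $\Phi_k(U)$ when convenient.

**Step 1: short geodesics.** By smooth convergence and the inverse function theorem, there are $\rho>0$ and a ball $V$ about $0$ with the following property. For large $k$, and for $k=\infty$, any $y,y'\in V$ are joined by a unique $g_k$-geodesic $[0,1]\to U$ whose initial velocity $v_k(y,y')$ has Euclidean norm less than $\rho$. Call this geodesic *short*. The smooth functions
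$$S_k(y,y')=-g_k(v_k,v_k)$$
converge smoothly to $S_\infty$.

If $V$ is small enough, then for large $k$:

$(*)$ Every causal geodesic of $\hat M$ with endpoints in $\Phi_k(V)$ is short.

Indeed, on a fixed compact ball $U'\subset U$ about $0$, all $g_k$-causal vectors satisfy $|v|\le C|v^0|$. The function $T_k$ is monotone along the geodesic and varies by at most $\operatorname{diam}V$. For small $V$, the geodesic therefore cannot leave $U'$, and its Euclidean length is at most $C\operatorname{diam}V$. The Christoffel symbols are uniformly bounded on $U'$, so its Euclidean speed varies by a bounded factor. This gives $(*)$.

**Step 2: a limit geodesic.** Fix $r>0$ so small that, for large $k$, $g_k$-causal curves from $0$ remain in a fixed compact subset of $V$ while $|y^0|\le r$. Follow $c$ to the past from $b_k=\Phi_k(0)$. It reaches $y^0=-r$ at some point $a_k$, since otherwise it would have an endpoint in $\Phi_k(V)$.

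In the coordinates of $O$ we have $a_k,b_k\to o$ and $b_k=a_k+h_ke_0$ with $h_k>0$. Let $\gamma_k$ be a maximizer in $O$ from $a_k$ to $b_k$, and let $\ell_k>0$ be its $g_k$-length. By (3),
$$L_k\ell_k=d(a_k,b_k),\qquad d(a_k,b_k)/h_k\to1. \tag{6}$$
The curve $\gamma_k$ lies in $V$ and is short. Along a subsequence it converges smoothly to a causal $g_\infty$-geodesic $\gamma$ running from $\{y^0=-r\}$ to $0$, and $\ell_k\to\ell\ge0$. The case $\ell=0$, in which $\gamma$ is null, is allowed.

**Step 3: transverse displacements.** Fix $s_0\in(0,1)$ and $Y\perp\dot\gamma(s_0)$. Since $\dot\gamma(s_0)\ne0$, there are vectors $Y_k\to Y$ at $\gamma_k(s_0)$ that are $g_k$-orthogonal to $\dot\gamma_k(s_0)$. For small $|w|$, put
$$z_k(w)=\exp^{g_k}_{\gamma_k(s_0)}(wY_k).$$
By the first variation formula, $\partial_wS_k(\gamma_k(s),z_k(w))=0$ at $w=0$. Taylor's formula therefore gives
$$S_k(\gamma_k(s),z_k(w))=(s-s_0)^2\ell_k^2-w^2A_k(s,w), \tag{7}$$
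where the $A_k$ are smooth and converge smoothly to the corresponding function $A_\infty$ for $g_\infty$.

Fix $s_1\in(0,s_0)$. The $A_k$ are uniformly bounded. So for every sufficiently small $\mu>0$, independent of $k$, the expression (7) is positive whenever
$$0\le w\le\mu\ell_k,\qquad s\in[0,s_1]\cup\{1\}.$$
For such $w$, and for $s\in[0,s_1]$, the broken short geodesic $\gamma_k(s)\to z_k(w)\to b_k$ is thus timelike. By continuity in $w$, it is future-directed.

This broken geodesic lies in $O$ when $w=0$. The set of $w\in[0,\mu\ell_k]$ for which it lies in $O$ is open, and it is closed by part 3 of Lemma 1. Hence $z_k:=z_k(\mu\ell_k)$ lies chronologically between $\gamma_k(s)$ and $b_k$ within $O$.

By $(*)$, the maximizer from $\gamma_k(s)$ to $z_k$ is the short geodesic. So (6) and (7) give
$$\frac{d(\gamma_k(s),z_k)^2}{h_k^2}\longrightarrow(s-s_0)^2-\mu^2A_\infty(s,\mu\ell),\qquad s\in[0,s_1]. \tag{8}$$

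**Step 4: comparison with the flat model.** Now work in the coordinates of $O$. The vectors $(z_k-a_k)/h_k$ are bounded, so a subsequence converges to some $\zeta$. By (4), $(\gamma_k(s)-a_k)/h_k\to se_0$. By (3), the limit in (8) equals
$$(s-\zeta^0)^2-|\bar\zeta|^2 .$$
It follows that $s\mapsto A_\infty(s,\mu\ell)$ is affine on $[0,s_1]$. Letting $\mu\to0$ and then $s_1\to s_0$ shows that $A_\infty(\cdot,0)$ is affine on $[0,s_0]$.

The standard expansion of the world function at $\gamma(s_0)$ is
$$-S_\infty(\exp X,\exp X')=g_\infty(X-X',X-X')-\tfrac13R(X,X',X',X)+O\big((|X|+|X'|)^5\big).$$
Take $X=(s-s_0)\dot\gamma(s_0)$ and $X'=wY$. The coefficient of $w^2$ is
$$A_\infty(s,0)=g_\infty(Y,Y)-\tfrac13R(Y,\dot\gamma,\dot\gamma,Y)\,(s-s_0)^2+O(|s-s_0|^3).$$
Hence $R(Y,\dot\gamma,\dot\gamma,Y)=0$. Since $s_0$ and $Y$ were arbitrary, $\gamma$ is tide-free. ∎

## 6. Models without tide-free segments

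Let $G$ be a simply connected Lie group with a left-invariant frame $E_i$ satisfying
$$[E_2,E_3]=\epsilon_1E_1,\qquad[E_3,E_1]=\epsilon_2E_2,\qquad[E_1,E_2]=\epsilon_3E_3,\qquad\epsilon_i\in\{0,\pm1\}.$$
With $\xi^i$ the dual coframe, consider
$$g=-dt^2+\sum_ia_i(t)^2(\xi^i)^2. \tag{9}$$

**Lemma 3.** Let $\epsilon_1=0$. Suppose that the $a_i$ are analytic on $(0,T)$, and that $\log a_i/\log t\to p_i$ as $t\to0$, where
$$-1<p_1<0<p_2,p_3<1.$$
Assume that either

1. $\epsilon_2=\epsilon_3=0$ and $p_2\ne p_3$, or
2. $\epsilon_2\epsilon_3<0$.

Then (9) has no tide-free segment. In particular, a vacuum Kasner metric with three distinct exponents has none.

*Proof.* Suppose that $\gamma$ is tide-free. By analyticity, so is its maximal extension to the past, on which $t\to0$. Its projection to $G$ converges, because $\int_0dt/a_i<\infty$. Hence the right-invariant vector fields $Z$, which are Killing fields, have bounded components in the frame $E_i$ along $\gamma$ as $t\to0$.

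The affine parameter $s$ has a finite limit as $t\to0$. This is clear if $\gamma$ is timelike. If $\gamma$ is null, some conserved momentum $g(Z,\dot\gamma)$ is nonzero. This gives $\dot t\ge c/a_1$ for small $t$, and $\int_0a_1\,dt<\infty$. Normalize the limit to be $s=0$.

The right-invariant fields with $g(Z,\dot\gamma)=0$ form a space $\mathfrak k$ of dimension at least $2$. They are Jacobi fields along $\gamma$. Consider them in the positive definite bundle $\dot\gamma^\perp$ if $\gamma$ is timelike, or $\dot\gamma^\perp/\dot\gamma$ if it is null. Since $\gamma$ is tide-free, their second covariant derivatives in this bundle vanish. Thus
$$g(Z,Z)=|Z_0+sZ_1|^2,\qquad Z\in\mathfrak k,$$
for constant Euclidean vectors $Z_0,Z_1$. In particular, $g(Z,Z)$ is bounded as $s\to0$.

The ideal $\mathfrak a=\operatorname{span}(E_2,E_3)$ contains all brackets, so the $E_1$-component of a right-invariant field is constant. Since $a_1\to\infty$, this component vanishes for $Z\in\mathfrak k$. Therefore $\mathfrak k$ has dimension exactly $2$ and spans $\mathfrak a$ at each point. Since $a_2,a_3\to0$, we get $Z_0=0$. Thus
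$$g(Z,Z)=s^2|Z_1|^2,\qquad Z\in\mathfrak k. \tag{10}$$

In case 1, (10) makes $a_2/a_3$ constant, contrary to $p_2\ne p_3$.

In case 2, fix a point of $\gamma$. As $\dot\gamma\perp\mathfrak a$, it equals $X=\alpha\partial_t+\beta E_1$ there, for constants $\alpha,\beta$. The field $X$ commutes with right-invariant fields. So (10) gives $\mathcal L_Xg=(2/s)g$ on $\mathfrak a$ at that point. Hence
$$0=(\mathcal L_Xg)(E_2,E_3)=\beta\,(\epsilon_2a_2^2-\epsilon_3a_3^2),$$
and $\beta=0$. But then $\dot\gamma$ is orthogonal to all right-invariant fields, contradicting $\dim\mathfrak k=2$. ∎

## 7. Proof of Theorem 2

A $T^3$-Gowdy vacuum metric on $(0,\infty)\times T^3$ has the form
$$g=t^{-1/2}e^{\lambda/2}(-dt^2+d\theta^2)+t\big[e^P(d\sigma+Q\,d\delta)^2+e^{-P}d\delta^2\big]. \tag{11}$$
Put $D=t\partial_t$, $E=t\partial_\theta$ and $W=(DP,\ EP,\ e^PDQ,\ e^PEQ)$. The field equations give
$$\begin{aligned}
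DW_1&=EW_2+W_3^2-W_4^2, & DW_2&=EW_1+W_2,\\
DW_3&=EW_4-W_1W_3+W_2W_4, & DW_4&=EW_3+W_4+W_1W_4-W_2W_3,\\
D\lambda&=|W|^2, & E\lambda&=2(W_1W_2+W_3W_4).
\end{aligned}\tag{12}$$

Two transformations act locally on solutions $(P,Q)$. The *inversion*
$$\operatorname{Inv}(P,Q)=\Big(P+\log(Q^2+e^{-2P}),\ \frac{Q}{Q^2+e^{-2P}}\Big)$$
is the involution induced by exchanging $\sigma$ and $\delta$. The *Gowdy-to-Ernst transformation* GE replaces $P$ by $-P-\log t$, and replaces $W$ by $(-1-W_1,\,-W_2,\,W_4,\,W_3)$.

Call a solution *regular at $\theta_0$* if, on an interval $I$ about $\theta_0$, there are smooth functions $v$ and $q$, with $0<v<1$, such that the following hold in every $C^m(I)$ as $t\to0$:
$$DP+v\to0;\qquad P+v\log t,\quad t^{-2v}(Q-q),\quad t^{-2v}DQ\quad\text{are bounded}. \tag{13}$$

Ringström's generic set consists of solutions with finitely many nondegenerate true and false spikes, and with asymptotic velocity in $(0,1)$ elsewhere. He proved [R4, R5] that it is open and dense in the $C^\infty$ topology, and that each of its solutions satisfies one of the following at every $\theta_0$:

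* (i) $(P,Q)$ is regular;
* (ii) $\operatorname{Inv}(P,Q)$ is regular (false spike);
* (iii) $\operatorname{Inv}\circ\operatorname{GE}(P,Q)$ is regular, with $q(\theta_0)=0$ (true spike).

These spacetimes are future causally geodesically complete [R3]. By (F1) and (F2), it suffices to verify the hypothesis of Theorem B.

Along a past-inextendible timelike curve, $t\to0$ and $|\theta-\theta_0|\le t$ for some $\theta_0$. Choose points of the curve with coordinates $(t_k,\theta_k)$, where $t_k\to0$, and rescale by
$$t=t_ks,\qquad\theta=\theta_k+t_ky.$$
We claim that, after exchanging $\sigma$ and $\delta$ in case (ii),
$$W\to(-v_*,0,0,0)\ \text{ in }C^\infty_{loc}(\{s>0\}),\qquad v_*\in(0,1)\cup(1,2). \tag{14}$$
On compact sets of $(s,y)$ we have $|\theta-\theta_0|=O(t)$. By (12), it is enough to prove convergence of $W$ and all its $y$-derivatives.

In cases (i) and (ii), (13) gives
$$W_1\to-v(\theta_0),\qquad W_2=O(t|\log t|),\qquad W_3=O(t^{v}),\qquad W_4=O(t^{1-v}).$$
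It also shows that all their $y$-derivatives tend to zero. So (14) holds with $v_*=v(\theta_0)$.

In case (iii), let $(\tilde P,\tilde Q)$ be the regular solution and put $z=e^{\tilde P}\tilde Q$. Since $q(\theta_0)=0$, (13) gives $z=O(t^{1-v}+t^{v})$. Thus $z\to0$, and likewise for its $y$-derivatives. For $(P',Q')=\operatorname{Inv}(\tilde P,\tilde Q)=\operatorname{GE}(P,Q)$, direct differentiation gives
$$\begin{pmatrix}dP'\\ e^{P'}dQ'\end{pmatrix}=\frac1{1+z^2}\begin{pmatrix}z^2-1&2z\\2z&1-z^2\end{pmatrix}\begin{pmatrix}d\tilde P\\ e^{\tilde P}d\tilde Q\end{pmatrix}.$$
So the vector $W$ of $(P',Q')$ tends to $(v(\theta_0),0,0,0)$. Undoing GE gives (14) with $v_*=1+v(\theta_0)$.

Let $P_k,Q_k,\lambda_k$ be the values at $(t_k,\theta_k)$, and put $L_k^2=t_k^{3/2}e^{\lambda_k/2}$. On the universal cover use the coordinates $s$, $y$ and
$$\sigma'=L_k^{-1}t_k^{1/2}e^{P_k/2}(\sigma+Q_k\delta),\qquad\delta'=L_k^{-1}t_k^{1/2}e^{-P_k/2}\delta,$$
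with the last two translated to vanish at the chosen point. Then $L_k^{-2}g$ again has the form (11), with the functions
$$P-P_k,\qquad e^{P_k}(Q-Q_k),\qquad\lambda-\lambda_k .$$
These vanish at $(s,y)=(1,0)$. By (14) and (12), they converge smoothly to $-v_*\log s$, $0$ and $v_*^2\log s$ respectively. With $T_k=t/t_k-1$, we obtain the blow-up
$$s^{(v_*^2-1)/2}(-ds^2+dy^2)+s^{1-v_*}d\sigma'^2+s^{1+v_*}d\delta'^2 .$$
This is the vacuum Kasner metric with exponents
$$\frac{v_*^2-1}{v_*^2+3},\qquad\frac{2(1-v_*)}{v_*^2+3},\qquad\frac{2(1+v_*)}{v_*^2+3}.$$
They are distinct unless $v_*\in\{0,\pm1,\pm3\}$, which (14) excludes. Lemma 3 and Theorem B finish the proof. ∎

## 8. Proof of Theorem 3

The NUT and Taub–NUT solutions have classical smooth extensions. Consider any other solution. On the universal cover it has the form (9) with all $\epsilon_i\ne0$. In type VIII, one end is singular and the other is causally geodesically complete. In type IX, both ends are singular. (See [R1].) By (F1), (F2) and time reversal, it suffices to treat a singular past end.

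Near that end the mean curvature $H=\sum_i\dot a_i/a_i$ is positive. For $\{i,j,l\}=\{1,2,3\}$, put
$$p_i=\frac{\dot a_i}{Ha_i},\qquad N_i=\frac{\epsilon_ia_i}{Ha_ja_l},\qquad r_i=\tfrac12\big(N_i^2-(N_j-N_l)^2\big).$$
In the time $\tau$ defined by $d\tau=H\,dt$, the singularity is at $\tau=-\infty$. The vacuum equations are
$$N_i'=(2p_i-V)N_i,\qquad p_i'=-Vp_i-r_i,\qquad V:=1-\sum_ip_i^2=-\sum_ir_i, \tag{15}$$
together with $\frac{d}{dt}H^{-1}=\sum_i p_i^2$.

The states with all $N_i=0$ are equilibria, called Kasner points. Let $\mathsf Q$ be the one with $p=(-\frac13,\frac23,\frac23)$. Up to permutation, it is the only non-flat Kasner point with two equal exponents. Let $\mathcal A$ be the set of limit points of the solution as $\tau\to-\infty$. It is closed and invariant.

We use the attractor theorems of Ringström [R1, R2] and, for type VIII, of Brehm [B]; see also the summary in [BG]. They imply that one of the following holds.

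* (a) $N_iN_j\to0$ for all $i\ne j$, and $\mathcal A$ contains a non-flat Kasner point.
* (b) The type is VIII and, after relabelling, $N_2N_3<0$ and $\mathsf Q\in\mathcal A$.

**Lemma 4.** The set $\mathcal A$ contains a state whose spacetime satisfies the hypotheses of Lemma 3, after relabelling.

*Proof.* We may assume that $\mathcal A$ contains no Kasner point with distinct exponents. In both (a) and (b) we can then arrange that $\mathsf Q\in\mathcal A$ and that $N_2N_3\le0$ on $\mathcal A$.

Choose a closed ball $\mathcal D$ about $\mathsf Q$ so small that all its other Kasner points have distinct exponents, and that on $\mathcal D$
$$2p_1-V<-\tfrac12,\qquad 2p_2-V>1,\qquad 2p_3-V>1.$$
In $\mathcal D$, a nonzero $|N_1|$ grows exponentially as $\tau$ decreases. So our solution lies outside $\mathcal D$ at arbitrarily negative times.

Take $\tau_k\to-\infty$ along which the state tends to $\mathsf Q$. Let $\tau_k^*>\tau_k$ be the next time at which it lies on $\partial\mathcal D$. Then $\tau_k^*\to-\infty$. Also $\tau_k^*-\tau_k\to\infty$, since $\mathsf Q$ is an equilibrium. A subsequence of the states at $\tau_k^*$ therefore converges to a point $x\in\mathcal A\cap\partial\mathcal D$ whose whole backward orbit lies in $\mathcal D$.

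It follows that $N_1(x)=0$, and that $N_2,N_3$ decay exponentially along this backward orbit. By (15), the orbit converges to a Kasner point in $\mathcal A\cap\mathcal D$, which must be $\mathsf Q$. The point $x\neq\mathsf Q$ is itself not a Kasner point.

Suppose that exactly one of $N_2(x),N_3(x)$ is nonzero, say $N_2(x)$. Then (15) reads
$$p'=V\big((1,-1,1)-p\big),\qquad V=\tfrac12N_2^2>0 .$$
So the orbit runs along a chord of the Kasner circle, from $\mathsf Q$ to $(\frac37,-\frac27,\frac67)$. The latter point lies in $\mathcal A$ and has distinct exponents, a contradiction.

Therefore $N_2(x)N_3(x)<0$. The spacetime generated by $x$ is analytic and has $\frac d{dt}H^{-1}\to1$ at its past end. That end is thus at a finite time, say $t=0$. Then $tH\to1$, and $t\dot a_i/a_i\to p_i(\mathsf Q)$. This is case 2 of Lemma 3. ∎

It remains to show that the spacetime of a state $x\in\mathcal A$ occurs as a blow-up along every past-inextendible timelike curve.

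Choose times $t_k$ approaching the singularity at which the state tends to $x$. Let $(t_k,m_k)$ be the corresponding points of the curve, and put $L_k=1/H(t_k)$. The Lie algebra basis
$$F_i^{(k)}=\frac{L_k}{a_i(t_k)}E_i=|N_jN_l|^{1/2}(t_k)\,E_i$$
is bounded in $k$, and its structure constants are the $N_i(t_k)$. Hence
$$\Phi_k(y)=\Big(t_k+L_ky^0,\ m_k\exp\sum_iy^iF_i^{(k)}\Big)$$
is an embedding on a fixed small ball. Take $T_k=(t-t_k)/L_k$.

In exponential coordinates, the left-invariant coframe dual to $F_i^{(k)}$ depends analytically on the structure constants. So it converges smoothly. The functions $a_i(t_k+L_ky^0)/a_i(t_k)$ also converge smoothly, by scale invariance of the vacuum equations and smooth dependence of their solutions on the initial state. Thus $L_k^{-2}\Phi_k^*g$ converges smoothly to a region of the spacetime generated by $x$.

Lemmas 3 and 4 now verify the hypothesis of Theorem B, and Theorem 3 follows. ∎
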